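# Generators and relations for wild fundamental groups of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper we extend Grothendieck's finiteness theorem for tame covers of curves to wildly ramified covers. Let $X$ be a smooth projective curve of genus $g$ over an algebraically closed field of characteristic $p$. We bound the number of $G$-covers of $X$ with prescribed local behaviour by $|G|^\chi$, for every finite group $G$. The exponent $\chi$ depends only on $g$ and on the slopes, and it is optimal. We deduce that the fundamental group with modulus $D$ is generated by its inertia groups and $2g+\deg D-1$ further elements, and that it is finitely presented relative to its inertia groups. We then extend the generation statement to normal varieties of any dimension.

**Contents.** 1. Introduction. 2. Formal glueing for finite étale covers. 3. Framed torsors and a first bound. 4. The counting theorem. 5. Generators. 6. Relations. 7. Generalization to higher dimension. 8. Vistas.

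## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. Let $X$ be a smooth projective connected curve of genus $g$ over $k$, and let $U$ be the complement of $r\ge1$ points. By Grothendieck's theorem [SGA1, XIII], the Galois group of a *tame* cover of $U$ is generated by $2g+r-1$ elements. Roughly speaking, a tame cover is described by a bounded amount of data, however large its group is.

Finding a substitute for this description in the wild case, that is, a Riemann existence theorem in characteristic $p$, is a long-standing problem (see [HOPS]). Much is known about wild covers, and we mention only [Ha1], [Ka], [Ra], [Ha2], [Pi], [KP], [Zh], [ESS]. The group $\pi_1(U)$ is not finitely generated, and bounding the ramification is not enough to repair this: the covers $y^{p^a}-y=x$ of $\mathbb A^1$ all have slope $1$. In this example, however, all the generators come from the inertia group.

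In this paper we settle the finiteness part of the problem. We have not seen it printed in exactly this form, so we spell it out. Once the slopes are bounded:

- how many covers have a given behaviour at the punctures?
- do the inertia groups and boundedly many elements generate the Galois group?
- do boundedly many relations suffice?

The difficulty is that wild covers need not lift to characteristic zero. They do lift if extra branch points are allowed [Ga], but the number of these points cannot be bounded in terms of the slopes. Our approach is to pay this price once for many covers. Using formal glueing, we assemble $q$ arbitrary covers with the same local behaviour into one cover of a new curve, whose genus is linear in $q$. The new cover has as many wild points as each of the old ones, and up to a Frobenius twist it has the same local type there. The price of lifting it is therefore independent of $q$, and it disappears as $q\to\infty$. This gives our first result.

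**Theorem 1** (see Theorem 4.1 and Corollary 4.5). *Let $S,T\subset X$ be disjoint finite sets with $S\neq\emptyset$, and let $\nu_x\ge1$ be real numbers for $x\in S$. Put*
$$\chi=2g-2+|T|+\sum_{x\in S}(\nu_x+1).$$
*Let $G$ be a finite group. For each $x\in S$, fix a $G$-torsor with slopes $\le\nu_x$ on the punctured formal neighbourhood of $x$. Up to isomorphism, at most $|G|^\chi$ $G$-torsors on $X\smallsetminus(S\cup T)$ are tame at $T$ and induce the given torsors at $S$.*

This is a non-abelian form of the bound on $H^1_c$ given by the Grothendieck–Ogg–Shafarevich formula. The order of $G$ may be divisible by $p$.

For an effective divisor $D=\sum m_x x\neq0$, let $\pi_1(X,D)$ be the quotient of $\pi_1(X\smallsetminus|D|)$ classifying the covers with slopes $\le m_x-1$ at each $x$. For reduced $D$ it is the tame fundamental group.

**Theorem 2** (see Theorem 5.3 and Corollary 5.4). *Choose any inertia subgroup of $\pi_1(X,D)$ at each point with $m_x\ge2$. These subgroups and $2g+\deg D-1$ further elements generate $\pi_1(X,D)$.*

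*In particular, a finite group $G$ acting faithfully on a curve of genus $g_Y\ge1$ is generated by one stabilizer from each wildly ramified orbit and at most $5+6(g_Y-1)/|G|$ further elements.*

Thus Grothendieck's number survives, provided the punctures are counted with multiplicity. It cannot in general be lowered by more than one (§5.3). Now let $J_x$ be the Galois group of the maximal extension with slopes $\le m_x-1$ of the local field at $x$.

**Theorem 3** (see Theorem 6.2). *Let $d=2g+\deg D-1$, and let $r$ be the number of points of $|D|$. Then $\pi_1(X,D)$ is the quotient of the free profinite product of the groups $J_x$ and a free profinite group of rank $d$ by $d+r$ relations.*

It is useful to compare these statements with the closest results we know.

1. Harbater [Ha1] compared local and global moduli of covers for $p$-groups, and Zhang [Zh] did so for cyclic-by-$p$ groups. Katz [Ka] proved that local covers extend canonically to $\mathbb G_m$. Theorem 1 is a bound valid for all finite groups.
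2. Esnault, Shusterman and Srinivas [ESS] proved that the tame fundamental group is finitely presented. They deduced the same for the covers that become tame on a fixed auxiliary cover; see also [KP] for formal orbifolds. Passing to an auxiliary cover multiplies the bounds by its degree. No single auxiliary cover works for $\pi_1(X,D)$, and our bounds involve none.
3. The curves produced by our construction are lifted by means of Garuti's theorem [Ga]. Applied directly, it gives only Proposition 3.4, whose exponent depends on the local covers themselves.

Finally, Theorem 2 has a counterpart in every dimension.

**Theorem 4** (see Theorem 7.1). *Let $X$ be a normal projective variety over $k$ and $D\ne0$ an effective Cartier divisor. Then $\pi_1(X,D)$ is generated by one inertia group for each irreducible component of $D$ and finitely many further elements.*

Let us say what these results rest on and what they leave open. All of them use the complex Riemann existence theorem. Theorems 2–4 also use the classification of finite simple groups, through [LT], while Theorem 1 does not. We bound the number of relations but do not write them down, so we obtain no existence theorem for covers.

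**Motivations and vistas.** The differential Galois group of an irregular connection on a complex curve is generated by the formal local groups, the monodromy and the Stokes multipliers [MR]. Wild ramification is traditionally compared with irregularity. Theorem 2 says that the Stokes multipliers have a counterpart in characteristic $p$: finitely many elements that serve for all covers with bounded slopes at once. We return to this in §8.

**Notations and conventions.** Generation in profinite groups is topological, and homomorphisms and cocycles are continuous. We write $\mathrm{FEt}(Y)$ for the category of finite étale $Y$-schemes.

For a point $x$ of a curve, $K_x$ is the completed local field and $I_x$ is its absolute Galois group. We write $I_x^{\nu+}$ for the closure of the union of the upper ramification groups $I_x^u$ with $u>\nu$. A finite étale $K_x$-scheme has *slopes $\le\nu$* if $I_x^{\nu+}$ acts trivially on its geometric points. Thus $\pi_1(X,D)$ is the quotient of $\pi_1(X\smallsetminus|D|)$ by the normal subgroup generated by the $I_x^{(m_x-1)+}$.

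## 2. Formal glueing for finite étale covers

The goal of this section is to put classical formal glueing ([FR], [Ar], [BL]) in the form we need. The result is a variant of the patching theorems of [HS], and we include the proof for completeness.

Let $R$ be a complete discrete valuation ring with uniformizer $\varpi$, fraction field $F$ and residue field $k$. Let $\mathcal X$ be a smooth projective $R$-curve with special fibre $X$. Let $\mathcal D\ne0$ be a relative effective Cartier divisor meeting $X$ in the finite set $\Sigma$. Put $\mathcal U=\mathcal X\smallsetminus\mathcal D$ and $U=X\smallsetminus\Sigma$.

For $x\in\Sigma$ let $A_x=\widehat{\mathcal O}_{\mathcal X,x}\simeq R[[s]]$, and let $\Delta_x\in A_x$ be an equation of $\mathcal D$. Put $\mathcal W_x=\operatorname{Spec}A_x[1/\Delta_x]$. Its special fibre is $\operatorname{Spec}K_x$.

**Proposition 2.1.** *Restriction is an equivalence*
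$$\mathrm{FEt}(\mathcal U)\simeq\mathrm{FEt}(U)\times_{\prod_x\mathrm{FEt}(K_x)}\prod_{x\in\Sigma}\mathrm{FEt}(\mathcal W_x).$$

*Proof.* We construct a quasi-inverse. Take $V\in\mathrm{FEt}(U)$, objects $W_x\in\mathrm{FEt}(\mathcal W_x)$, and identifications over the $K_x$. The normalization $B_x$ of $A_x$ in $W_x$ is finite and normal of dimension two. It is therefore Cohen–Macaulay, hence free over $A_x$.

By topological invariance of the étale site, $V$ and the identifications lift uniquely modulo $\varpi^m$. Formal glueing along $\Sigma$ on $\mathcal X\otimes R/\varpi^m$ combines the lift of $V$ and the algebras $B_x/\varpi^m$ into a finite locally free algebra. These algebras are compatible as $m$ varies. By Grothendieck's existence theorem they come from a finite locally free $\mathcal Y\to\mathcal X$, whose completion at $x$ is $B_x$.

Every point of $\mathcal U$ either specializes to a point of $U$ or lies in the image of some $\mathcal W_x$. Hence $\mathcal Y$ is étale over $\mathcal U$. The construction is functorial, and it restricts to the given data.

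Conversely, suppose the data come from $Y\in\mathrm{FEt}(\mathcal U)$. By excellence, the normalization of $\mathcal X$ in $Y$ has completion $B_x$ at $x$. So the construction recovers this normalization, and hence $Y$. ∎

Restriction preserves fibre products. We may therefore glue group schemes and torsors as well.

**Lemma 2.2.** *Let $Y_1,Y_2\in\mathrm{FEt}(\mathcal U)$. Every isomorphism $Y_{1,\bar F}\simeq Y_{2,\bar F}$ over $\mathcal U_{\bar F}$ extends uniquely over $\mathcal U_{R'}$, where $R'$ is the normalization of $R$ in some finite extension of $F$.*

*Proof.* The isomorphism is defined over a finite extension $F'$. The scheme $\mathcal U_{R'}$ is smooth over $R'$, hence normal. So $Y_{i,R'}$ is its normalization in $Y_{i,F'}$. ∎

By uniqueness, an isomorphism of torsors extends to an isomorphism of torsors. Note that $R'$ again has residue field $k$.

## 3. Framed torsors and a first bound

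In this section we introduce the sets to be counted, and we bound them by lifting to characteristic zero. We fix $S$ and $T$ as in Theorem 1 and put $U=X\smallsetminus(S\cup T)$. Let $\mathcal G$ be a finite étale group scheme of order $n$ over $U$, tame at $T$.

**Definition 3.1.** A *framed torsor* is a $\mathcal G$-torsor $P$ over $U$, tame at $T$, together with a point $\sigma_x\in P(K_x)$ for each $x\in S$. We write $\mathcal N(X,\mathcal G)$ for the set of isomorphism classes of framed torsors.

If $\mathcal G$ is commutative and $T=\emptyset$, this set is $H^1_c(U,\mathcal G)$.

### 3.1. Local lifts

We use the local form of Garuti's theorem ([Ga]; see also [Ob, §4] and [Sa, §2.5]).

**Theorem 3.2** (Garuti). *Let $L/k((s))$ be a finite Galois extension with group $\Gamma$. There are a finite extension $R$ of $W(k)$ and a $\Gamma$-Galois extension of $\operatorname{Frac}R[[s]]$ with the following property. If $B$ is the normalization of $R[[s]]$ in this extension, then $B/\varpi B$ is a domain whose fraction field is $\Gamma$-equivariantly isomorphic to $L$ over $k((s))$.*

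The discriminant of $B$ is not divisible by $\varpi$. By Weierstrass preparation, $B[1/\Delta]$ is therefore a $\Gamma$-torsor over $R[[s]][1/\Delta]$ lifting $L$, for some distinguished polynomial $\Delta$ of positive degree. Twisting a constant group by this torsor shows that the following number is finite.

**Definition 3.3.** Let $\mathcal H$ be a finite étale group scheme over $K\simeq k((s))$. We let $b(K,\mathcal H)$ be the least $b\ge1$ such that $\mathcal H$ lifts to a finite étale group scheme over $R[[s]][1/\Delta]$. Here $s$ ranges over the uniformizers of $K$, $R$ over the finite extensions of $W(k)$, and $\Delta$ over the distinguished polynomials of degree $b$.

This number is invariant under all isomorphisms of valued fields, including those that move the residue field. Indeed, automorphisms of $k$ lift to $W(k)$.

### 3.2. The first bound

**Proposition 3.4.** *Put $b_x=b(K_x,\mathcal G)$. Then*
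$$|\mathcal N(X,\mathcal G)|\le n^{\,2g+|T|+\sum_{x\in S}(b_x+1)}.$$

*Proof.* Choose $R$ over which all the local lifts are defined, and a smooth projective lift $\mathcal X$ of $X$ over $R$. Identify $A_x$ with $R[[s]]$ compatibly with the chosen uniformizers. For $x\in S$ let $\Delta_x$ be the polynomial of the local lift, and for $x\in T$ put $\Delta_x=s$. The schemes $\operatorname{Spec}A_x/\Delta_x$ are finite and flat over $R$. They form a relative divisor $\mathcal D$ of degree $|T|+\sum b_x$.

At $x\in T$, tame $K_x$-schemes lift functorially to $\mathcal W_x$ by means of the Kummer covers. Proposition 2.1 thus gives a lift $\widetilde{\mathcal G}$ of $\mathcal G$ to $\mathcal U$.

Let $(P,\sigma)$ be a framed torsor. At $x\in T$ we glue $P$ to its Kummer lift. At $x\in S$ we glue it, through $\sigma_x$, to the trivial torsor over $\mathcal W_x$. This gives a $\widetilde{\mathcal G}$-torsor $\widetilde P$ on $\mathcal U$, and hence a map
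$$\mathcal N(X,\mathcal G)\to H^1(\mathcal U_{\bar F},\widetilde{\mathcal G}).$$
By Lemma 2.2, the class of $\widetilde P_{\bar F}$ determines $P$. A given $P$ has at most $n^{|S|}$ framings, so the fibres of this map have at most $n^{|S|}$ elements.

Since $\bar F$ has characteristic zero, $\pi_1(\mathcal U_{\bar F})$ is generated by $2g+\deg\mathcal D$ elements. A cocycle is determined by its values on generators. The target therefore has at most $n^{2g+\deg\mathcal D}$ elements. ∎

## 4. The counting theorem

We keep the notations of §3. The main result of this section is the following.

**Theorem 4.1.** *Suppose that $\mathcal G$ has slopes $\le\nu_x$ at each $x\in S$, where $\nu_x\ge1$. Then*
$$|\mathcal N(X,\mathcal G)|\le n^\chi,\qquad\chi=2g-2+|T|+\sum_{x\in S}(\nu_x+1).$$

The proof occupies the rest of the section.

### 4.1. Replication

Let $R=k[[t]]$ and let $\Omega$ be an algebraic closure of $k((t))$. Fix a power $q$ of $p$, and positive integers $h_x$ prime to $p$ for $x\in S$. We apply §2 to $\mathcal X=X_R$ and $\mathcal U=U_R$. For a uniformizer $s$ at $x$ we then have $\mathcal W_x=\operatorname{Spec}k[[t,s]][1/s]$.

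For $x\in S$, let $\mathcal Z_x\to\mathcal W_x$ be the $\mathbb F_q$-torsor
$$y^q-y=t\,s^{-h_x}.$$
It is canonically trivial modulo $t$. For $x\in T$, let $\mathcal Z_x$ be the trivial torsor. By Proposition 2.1, these torsors and the trivial torsor on $U$ glue to an $\mathbb F_q$-torsor $\mathcal Z\to\mathcal U$. Its special fibre consists of $q$ disjoint copies of $U$.

Let $X'$ be the smooth compactification of $\mathcal Z_\Omega$, and let $f\colon X'\to X_\Omega$ be the induced map. It splits over $T$. Over $x\in S$ it is totally ramified, with the single break $h_x$ and different exponent $(q-1)(h_x+1)$. In particular $X'$ is connected.

Put $S'=f^{-1}(S)$, $T'=f^{-1}(T)$ and $\mathcal G'=f^*\mathcal G_\Omega$. Write $x'$ for the point above $x\in S$, and $g'$ for the genus of $X'$. Then
$$|S'|=|S|,\qquad|T'|=q|T|,\qquad 2g'-2=q(2g-2)+(q-1)\sum_{x\in S}(h_x+1).\tag{4.1}$$

**Proposition 4.2.** *There is an injection $\mathcal N(X,\mathcal G)^q\hookrightarrow\mathcal N(X',\mathcal G')$.*

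*Proof.* Let $(P_a,\sigma_a)_{a\in\mathbb F_q}$ be framed torsors. Place $P_a$ on the $a$-th copy of $U$ in the special fibre of $\mathcal Z$.

For $x\in S$, take the trivial $\mathcal G$-torsor on $\mathcal Z_x$. The points $\sigma_{a,x}$ identify its special fibre with $\coprod_aP_a|_{K_x}$. For $x\in T$, take the pullback of $\coprod_aP_a|_{K_x}$ along $\mathcal W_x\to\operatorname{Spec}K_x$.

By Proposition 2.1, these data glue to a $\mathcal G$-torsor $\mathcal P$ on $\mathcal Z$, with a section $\tau_x$ over $\mathcal Z_x$ for each $x\in S$. The torsor $\mathcal P_\Omega$ is tame at $T'$, and the $\tau_x$ frame it at $S'$.

Suppose that a second family yields $(\mathcal P^\dagger,\tau^\dagger)$, and that the two framed torsors over $\Omega$ are isomorphic. By Lemma 2.2, the isomorphism extends over some $R'$. For $x\in S$, the scheme $\mathcal Z_x\otimes_RR'$ is finite étale over the integral scheme $\operatorname{Spec}R'[[s]][1/s]$. Its pullback to $\Omega((s))$ is the spectrum of the field $K_{x'}$, so it is connected.

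The image of $\tau_x$ agrees with $\tau_x^\dagger$ at this point. Both are sections of a finite étale scheme, so they agree everywhere. Reducing modulo the maximal ideal of $R'$, we obtain $(P_a,\sigma_a)\simeq(P_a^\dagger,\sigma_a^\dagger)$ for every $a$. ∎

### 4.2. The local type after replication

We now show that the cost of lifting $\mathcal G'$ does not depend on $q$. The underlying phenomenon is familiar from the theories of close local fields [De] and of the field of norms [Wi]. We give a direct proof of the case we need.

Let $L/K$ be a totally ramified Galois extension of complete discretely valued fields, with group $\Gamma\neq1$. Normalize $v$ on $K$, and let $\alpha$ be a uniformizer of $L$. Put
$$\delta=\max_{\gamma\ne1}v(\gamma\alpha-\alpha),\qquad\eta(z)=\sum_{\gamma\in\Gamma}\min\bigl(z,v(\gamma\alpha-\alpha)\bigr).$$
The function $\eta$ is strictly increasing, and $\eta(z)\ge z$ for $z\ge0$. By [Se, IV, §3, Lemma 3],
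$$\eta(\delta)=1+(\text{the largest upper break of }L/K).\tag{4.2}$$

**Lemma 4.3.** *Suppose that $L/K$ has slopes $\le\nu$. Let $\iota_0,\iota_1\colon K\to K'$ be isometric embeddings into a complete valued field, with $v(\iota_1a-\iota_0a)>\nu+1$ for all $a\in\mathcal O_K$. Then the $\Gamma$-torsors $L\otimes_{K,\iota_0}K'$ and $L\otimes_{K,\iota_1}K'$ are isomorphic.*

*Proof.* Let $\Phi\in\mathcal O_K[Y]$ be the minimal polynomial of $\alpha$. Let $\beta$ be a root of $\iota_1\Phi$, let $\alpha_0$ be a root of $\iota_0\Phi$ nearest to $\beta$, and put $z=v(\beta-\alpha_0)$.

For every root $\alpha_1$ of $\iota_0\Phi$ we have $v(\beta-\alpha_1)=\min(z,v(\alpha_0-\alpha_1))$. Summing over the roots and using (4.2), we get
$$\eta(z)=v\bigl((\iota_0\Phi)(\beta)\bigr)>\nu+1\ge\eta(\delta).$$
Hence $z>\delta$. So there is a unique root $\lambda(\beta)$ of $\iota_0\Phi$ with $v(\beta-\lambda(\beta))>\delta$. By uniqueness, $\lambda$ commutes with the absolute Galois group of $K'$.

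For $\gamma\in\Gamma$, write $\gamma\alpha=Q(\alpha)$ with $Q\in\mathcal O_K[Y]$. Then $\gamma$ acts on the roots of $\iota_i\Phi$ through $\iota_iQ$. Since $\nu+1\ge\delta$, we have
$$v\bigl((\iota_1Q)(\beta)-(\iota_0Q)(\lambda(\beta))\bigr)>\delta.$$
Thus $\lambda$ is $\Gamma$-equivariant, and so it is an isomorphism of torsors. ∎

**Proposition 4.4.** *Let $x\in S$, and suppose that $h_x(q-1)/q>\nu_x$. Then*
$$b(K_{x'},\mathcal G')=b\bigl(\Omega((s)),\mathcal G_\Omega\bigr).$$

*Proof.* Write $h=h_x$ and $K=\Omega((s))$. The element $y$ has a pole of order $h$ in $K_{x'}$. Since $p\nmid h$, there is a uniformizer $u$ with $y=u^{-h}$. The equation of the cover becomes
$$s=c\,u^q\bigl(1-u^{h(q-1)}\bigr)^{-1/h},\qquad c\in\Omega,\quad c^h=t.$$

Let $\iota_1\colon K\to K_{x'}$ be the inclusion, and let $\iota_0$ be the continuous $\Omega$-embedding $s\mapsto cu^q$. Normalize $v(u)=1/q$, so that both are isometric. For $a\in\Omega[[s]]$,
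$$v(\iota_1a-\iota_0a)\ge1+h(q-1)/q>\nu_x+1.$$
Applying Lemma 4.3 to the splitting field of $\mathcal G_\Omega$ over $K$, we get $\mathcal G'|_{K_{x'}}\simeq\iota_0^*\mathcal G_\Omega$. (If $\mathcal G_\Omega$ is constant over $K$, this is obvious.)

Now $\iota_0(a)=\theta(a^q)$, where $\theta\colon K\to K_{x'}$ is the isomorphism of valued fields given by $s\mapsto c^{1/q}u$ and by $\lambda\mapsto\lambda^{1/q}$ on $\Omega$. Pullback along the absolute Frobenius is isomorphic to the identity on $\mathrm{FEt}(K)$. Hence $\mathcal G'|_{K_{x'}}\simeq\theta^*\mathcal G_\Omega$. We conclude by the invariance of $b$. ∎

### 4.3. Completion of the proof

*Proof of Theorem 4.1.* We use replication twice.

*Step 1: the bound $n^{\chi+2|S|}$.* Choose integers $h_x$ prime to $p$ with $\nu_x<h_x\le\nu_x+2$. For all large $q$, Proposition 4.4 applies at every $x\in S$. The number $B=\sum_x\bigl(b(K_{x'},\mathcal G')+1\bigr)$ is then independent of $q$. Propositions 4.2 and 3.4, the latter applied over $\Omega$, give
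$$|\mathcal N(X,\mathcal G)|^q\le n^{\,2g'+q|T|+B}.$$
Take $q$-th roots and let $q\to\infty$. By (4.1), we obtain
$$|\mathcal N(X,\mathcal G)|\le n^{\,2g-2+|T|+\sum(h_x+1)}\le n^{\chi+2|S|}.$$
This holds over every algebraically closed field of characteristic $p$.

*Step 2: removing the error.* Replicate now with $h_x=1$. Let $\psi$ be the Herbrand function of $K_{x'}/\Omega((s))$. We have $I_{x'}^{\psi(u)}=I_{x'}\cap I_x^u$, and $\psi(u)=1+q(u-1)$ for $u\ge1$. Hence $\mathcal G'$ has slopes $\le\nu'_x=1+q(\nu_x-1)$ at $x'$. By (4.1),
$$2g'-2+|T'|+\sum_{x\in S}(\nu_x'+1)=q\chi.$$
Proposition 4.2, together with Step 1 applied to $X'$, gives
$$|\mathcal N(X,\mathcal G)|^q\le n^{\,q\chi+2|S|}.$$
Letting $q\to\infty$ completes the proof. ∎

**Corollary 4.5.** *Theorem 1 holds.*

*Proof.* We may assume that there is a torsor $P_0$ of the required kind. The group scheme $\mathcal G=\underline{\mathrm{Aut}}(P_0)$ has order $|G|$, is tame at $T$, and has slopes $\le\nu_x$ at $x\in S$. The assignment $P\mapsto\underline{\mathrm{Isom}}(P_0,P)$ is injective on isomorphism classes. If $P$ has the prescribed local behaviour, the resulting $\mathcal G$-torsor admits a framing. ∎

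## 5. Generators

Let $D=\sum m_xx\neq0$ be an effective divisor and $\Pi=\pi_1(X,D)$. Let $S$ be the set of points with $m_x\ge2$, and $T$ the set of points with $m_x=1$. With $\nu_x=m_x-1$ we have $\chi=2g-2+\deg D$. For each $x\in S$ choose an inertia subgroup of $\Pi$, and let $H$ be the closed subgroup that they generate.

### 5.1. Cocycles and complements

**Lemma 5.1.** *Suppose that $S\ne\emptyset$. Let $N$ be a finite group on which $\Pi$ acts by automorphisms. At most $|N|^\chi$ cocycles $\Pi\to N$ are trivial on $H$.*

*Proof.* The action defines a group scheme $\mathcal G$ to which Theorem 4.1 applies. A cocycle $c$ defines a $\mathcal G$-torsor, tame at $T$, namely the set $N$ with the action $\gamma*a=c(\gamma)\,\gamma(a)$. If $c$ is trivial on $H$, the chosen inertia groups fix $1\in N$, and this element gives a framing.

An isomorphism between two such torsors is left multiplication by an element of $N$. If it preserves the framings, it fixes $1$. It is then the identity, and the two cocycles are equal. ∎

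To pass from counting to generation we follow the method of Gaschütz, as developed in [DVL]. We need the following result [LT, Lemma 5 of the arXiv version], which rests on [DL].

**Theorem 5.2.** *Let $L$ be a finite group with a unique minimal normal subgroup $N$, and suppose that $N$ is non-abelian. Suppose that $L$ can be generated by $e$ elements and that $L=\langle l_1,\dots,l_e\rangle N$. For $2\le d\le e$, at least $\frac{53}{90}|N|^d$ tuples $(a_i)\in N^d$ satisfy*
$$L=\langle l_1a_1,\dots,l_da_d,l_{d+1},\dots,l_e\rangle.$$

### 5.2. The generation theorem

**Theorem 5.3.** *The group $\Pi$ is generated by $H$ and $d=2g+\deg D-1$ elements.*

*Proof.* If $S=\emptyset$, this is Grothendieck's theorem. Assume that $S\ne\emptyset$, so that $\chi=d-1\ge0$. By compactness, it suffices to prove the statement for each finite quotient $G$ of $\Pi$. We still write $H$ for the image of $H$ in $G$.

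Suppose first that $\chi=0$. Let $w\in\mathbb F_2[G/H]$ be the basis vector of the trivial coset. The cocycle $\gamma\mapsto\gamma w-w$ vanishes on $H$. By Lemma 5.1 it vanishes identically, so $G=H$.

Now let $d\ge2$. We argue by induction on $|G|$, the trivial group being clear. Let $N$ be a minimal normal subgroup of $G$. By induction, $G=\langle H,g_1,\dots,g_d\rangle N$ for some $g_i\in G$. For $a\in N^d$ put
$$G_a=\langle H,g_1a_1,\dots,g_da_d\rangle.$$
Then $G_aN=G$. Call $a$ *bad* if $G_a\cap N=1$.

If $a$ is bad, then $G_a$ is a complement of $N$ containing $H$. It determines $a$, since $g_ia_i$ is its only element in $g_iN$. Let $\kappa\colon G\to G_a$ be the retraction with kernel $N$. Then $\gamma\mapsto\kappa(\gamma)\gamma^{-1}$ is a cocycle $G\to N$ for the conjugation action, and it is trivial exactly on $G_a$. By Lemma 5.1, there are at most $|N|^{d-1}$ bad tuples.

Suppose that $N$ is abelian, and choose $a$ which is not bad. The subgroup $G_a\cap N$ is non-trivial and is normalized by $G_aN=G$. It therefore equals $N$, and $G_a=G$.

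Suppose that $N$ is non-abelian, and let $C=C_G(N)$. The image of $N$ in $G/C$ is isomorphic to $N$ and has trivial centralizer. It is therefore the unique minimal normal subgroup of $G/C$. Apply Theorem 5.2 to the list formed by the $g_i$, the elements of $H$, and enough copies of $1$. We find that at least $\frac{53}{90}|N|^d$ tuples satisfy $G_aC=G$.

Since $|N|\ge60$, one of these tuples is not bad. For this tuple, $G_a\cap N$ is non-trivial and is normalized by $G_aC=G$. Again it equals $N$, and $G_a=G$. ∎

**Corollary 5.4.** *Let a finite group $G$ act faithfully on a smooth projective connected curve $Y$ of genus $g_Y\ge1$. Choose a point in each wildly ramified orbit. Then $G$ is generated by the stabilizers of these points and at most $5+6(g_Y-1)/|G|$ further elements.*

*Proof.* Put $X=Y/G$. If $Y\to X$ is étale, then $2g=2+2(g_Y-1)/|G|$ elements suffice.

Otherwise, let $x$ be a branch point. Let $\nu_x$ be its largest upper break, and let $\mathfrak d_x$ be the different exponent divided by the ramification index. In the notation of §4.2 we have $\mathfrak d_x=\sum_{\gamma\ne1}v(\gamma\alpha-\alpha)\ge\delta$. So (4.2) gives $\nu_x+1=\mathfrak d_x+\delta\le2\mathfrak d_x$.

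Put $m_x=\lceil\nu_x\rceil+1$. At a wild point $\mathfrak d_x\ge1$, while at a tame point $m_x=1$ and $\mathfrak d_x\ge\frac12$. In both cases $m_x\le3\mathfrak d_x$. The Riemann–Hurwitz formula now gives
$$2g-1+\deg D\le2g-1+3\Bigl(\frac{2g_Y-2}{|G|}-2g+2\Bigr)\le5+\frac{6(g_Y-1)}{|G|}.$$
Since $G$ is a quotient of $\pi_1(X,D)$, Theorem 5.3 applies. ∎

### 5.3. Optimality

Let $T=\emptyset$. Let $\varphi\in\mathcal O(U)$ have a pole of order $\nu_x$ at each $x\in S$, where $\nu_x$ is a positive integer prime to $p$. Choose a prime $\ell\ne p$ and put $M=\mathbb F_\ell(\zeta_p)$. Let $C=\mathbb Z/p$ act on $M$ through a non-trivial character, and let $\pi_1(U)$ act through the cover $y^p-y=\varphi$.

The wild inertia groups have no non-zero invariants in $M$, so $H^*(K_x,M)=0$. By the Grothendieck–Ogg–Shafarevich formula, $H^1_c(U,M)=H^1(U,M)$ has dimension $\chi$ over the field $M$. Thus *equality holds in Theorem 4.1*.

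The classes in $H^1(U,M^a)$ give at least $|M|^{a\chi}/p$ non-isomorphic torsors under $M^a\rtimes C$, all with the same local behaviour. Letting $a\to\infty$ shows that the exponent in Theorem 1 is optimal.

Finally, a basis of $H^1(U,M)$ defines a homomorphism $\Pi\to M^\chi\rtimes C$. It is surjective. Otherwise a non-trivial linear combination of the basis cocycles would factor through $C$, and so would be a coboundary. The inertia groups map to conjugates of $C$, and we may choose them to map to $C$ itself. At least $\chi=d-1$ further generators are then needed.

## 6. Relations

The goal of this section is to bound the number of relations among the generators of Theorem 5.3. As in [ESS], we reduce the problem to an estimate for finite modules. The following criterion is standard (compare [Lu]).

**Lemma 6.1.** *Let $\mathfrak r$ be a closed normal subgroup of a profinite group $\Phi$, and let $e\ge1$. Suppose that $|\operatorname{Hom}_\Phi(\mathfrak r,M)|\le|M|^e$ for every finite simple $\Phi/\mathfrak r$-module $M$. Then $\mathfrak r$ is generated by $e$ elements as a closed normal subgroup.*

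*Proof.* By compactness we may assume that $\Phi$ is finite. Consider the normal subgroups of $\Phi$ that are maximal among those properly contained in $\mathfrak r$. Dividing by their intersection does not affect normal generation of $\mathfrak r$. After doing so, $\mathfrak r$ is a direct product of minimal normal subgroups of $\Phi$.

The product of the non-abelian factors is normally generated by one element. The abelian factors are simple $\Phi/\mathfrak r$-modules. If $M$ occurs with multiplicity $a$, then $|\operatorname{End}_\Phi M|^a\le|M|^e$. So $a\le e\dim_{\operatorname{End}_\Phi M}M$, and $M^a$ is generated by $e$ elements.

These pieces have no common simple quotient. Componentwise products of their generators therefore normally generate $\mathfrak r$. ∎

Let $\Sigma=|D|$, $r=|\Sigma|$ and $\pi=\pi_1(X\smallsetminus\Sigma)$. For each $x\in\Sigma$ fix a homomorphism $I_x\to\pi$ in the canonical conjugacy class, and put $J_x=I_x/I_x^{(m_x-1)+}$. Let $\Phi$ be the free profinite product of the $J_x$ and a free profinite group of rank $d$. Theorem 5.3 gives a surjection $\Phi\to\Pi$ extending the maps $J_x\to\Pi$. Let $\mathfrak r$ be its kernel.

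**Theorem 6.2.** *The group $\mathfrak r$ is generated by $d+r$ elements as a closed normal subgroup of $\Phi$.*

*Proof.* Let $M$ be a finite simple $\Pi$-module. We show that $|\operatorname{Hom}_\Phi(\mathfrak r,M)|\le|M|^{d+r}$.

*Step 1: an obstruction map.* The fundamental group $\pi$ of an affine curve over $k$ is projective [NSW, §10.1]. So $\pi\to\Pi$ lifts to a homomorphism $j\colon\pi\to\Phi$. For $\gamma\in I_x$, write $\bar\gamma$ for its image in $J_x\subset\Phi$. Given $\phi\in\operatorname{Hom}_\Phi(\mathfrak r,M)$, the formula
$$z_x(\gamma)=\phi\bigl(j(\gamma)\bar\gamma^{-1}\bigr)$$
defines a cocycle $I_x\to M$, which is additive in $\phi$. We obtain a homomorphism
$$o\colon\operatorname{Hom}_\Phi(\mathfrak r,M)\to\operatorname{coker}\Bigl(H^1(\pi,M)\to\bigoplus_{x\in\Sigma}H^1(I_x,M)\Bigr).$$

The target embeds in $H^2_c(X\smallsetminus\Sigma,M)$. If $|M|$ is prime to $p$, this group is a quotient of $M$, by duality. If $M$ is a $p$-group it vanishes, because a proper curve over $k$ has $p$-cohomological dimension $\le1$ [SGA4, X, §5]. So the image of $o$ has at most $|M|$ elements.

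*Step 2: the kernel of $o$.* Suppose that $o(\phi)=0$. There is then a cocycle $\zeta\colon\pi\to M$ such that $\zeta|_{I_x}-z_x$ is a coboundary for every $x$.

Let $\mathfrak k=\ker(\pi\to\Pi)$. On $\mathfrak k$, both $\zeta$ and $\phi\circ j$ are $\pi$-equivariant homomorphisms. They agree on each $I_x^{(m_x-1)+}$, because there $\bar\gamma=1$ and coboundaries vanish. These subgroups normally generate $\mathfrak k$, so $\zeta=\phi\circ j$ on $\mathfrak k$.

Let $\pi$ act on $\mathfrak r$ through $j$. The map $(\rho,\gamma)\mapsto\phi(\rho)+\zeta(\gamma)$ is a cocycle on $\mathfrak r\rtimes\pi$. The surjection $\mathfrak r\rtimes\pi\to\Phi$ has kernel $\{(j(\gamma)^{-1},\gamma):\gamma\in\mathfrak k\}$, and we have just seen that the cocycle vanishes there. It therefore descends to a cocycle $c\colon\Phi\to M$ with $c|_{\mathfrak r}=\phi$ and $c\circ j=\zeta$.

For $\gamma\in I_x$ we have $c(\bar\gamma)=\zeta(\gamma)-z_x(\gamma)$. Thus $c$ is a coboundary on every $J_x$. After subtracting a global coboundary, which does not change $c|_{\mathfrak r}$, we may assume that $c$ vanishes on one fixed $J_x$. Then $c$ is determined by $r-1$ coboundaries and by its values on the $d$ free generators. Hence $|\ker o|\le|M|^{d+r-1}$.

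The two steps give the required bound, and Lemma 6.1 concludes the proof. ∎

## 7. Generalization to higher dimension

In this section $X$ is a normal connected projective variety over $k$, $D\ne0$ is an effective Cartier divisor, and $U=X\smallsetminus|D|$.

We say that a finite étale cover of $U$ has *ramification bounded by $D$* if the following holds. Let $\Omega\supset k$ be algebraically closed, let $C$ be a smooth projective connected $\Omega$-curve, and let $\iota\colon C\to X$ be a $k$-morphism whose image is not contained in $|D|$. Write $\iota^*D=\sum m_yy$. Then the pullback of the cover has slopes $\le m_y-1$ at every $y\in|\iota^*D|$. We let $\pi_1(X,D)$ be the quotient of $\pi_1(U)$ classifying these covers.

Fix a projective embedding of $X$. Let $\iota\colon C\to X$ be the geometric generic linear section of dimension one, and let $g_C$ be its genus.

**Theorem 7.1.** *Choose an inertia subgroup of $\pi_1(X,D)$ at the generic point of each component of $D$. These subgroups and $2g_C+2(D\cdot C)-1$ further elements generate $\pi_1(X,D)$.*

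*Proof.* Since $X$ is normal, $C$ avoids its singular locus, and $C$ is smooth by Bertini's theorem. A connected finite étale cover of $U$ is irreducible. Its pullback to $C$ is then irreducible as well [Jo, Théorème 6.3]. We therefore have a surjection
$$\pi_1(C,\iota^*D)\twoheadrightarrow\pi_1(X,D).$$

As $C$ is generic, each point $y$ of $\iota^*D$ maps to the generic point $\xi$ of a component of $D$. The local injection $\mathcal O_{X,\xi}\to\widehat{\mathcal O}_{C,y}$ extends to the strict henselization. So $I_y$ maps into a conjugate of the chosen inertia group at $\xi$.

By Theorem 5.3, $\pi_1(X,D)$ is generated by $2g_C+(D\cdot C)-1$ elements and at most $(D\cdot C)$ such conjugates. Adding the conjugating elements gives the result. ∎

## 8. Vistas

We close with three questions that we do not answer.

**The relations.** Stokes multipliers lie in explicit unipotent subgroups and satisfy one product relation. The generators of Theorem 5.3 come from a counting argument and have no such description. Finding one would turn Theorem 6.2 into an existence theorem for wild covers.

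**Smaller slopes.** Theorem 4.1 sees only the largest slope at each point, whereas the Grothendieck–Ogg–Shafarevich formula sees all of them. It is natural to ask for a non-abelian bound involving the indices of the fixed subgroups of all the groups $I_x^u$.

**Rigid spaces.** The fundamental group of a smooth proper rigid space over $\mathbb C_p$ is expected to be finitely generated [AHLS]. Replication controls covers with a fixed behaviour at the boundary of a curve. To approach this expectation in the same way, one would also have to bound the number of boundary behaviours.
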